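# Bounds of the right order for list decoding of binary codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider binary codes with at most $L$ codewords in any Hamming ball whose relative radius is $\epsilon$ below the zero-rate radius. We show that their best rate lies between $2\epsilon^2$ and $C\epsilon^2(1+L^{-1}\log\frac1\epsilon)$, where $C$ is an absolute constant. This determines the rate-radius tradeoff up to a constant factor for all $L$ and all $\epsilon\ge2^{-L}$. The same method gives an exact result for the binary symmetric channel: for large $L$, the random coding exponent is the true list-$L$ error exponent down to rates of order $L^{-3}$. This order is best possible, whereas the classical critical rate has order $L^{-2}$. Both proofs build a list one codeword at a time and pay the logarithmic loss of linear programming only once.

## I. Main results and discussion

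How much better than a random code can a code be, if the decoder may output $L$ messages? The question goes back to Elias and Wozencraft [1], [2], and can be asked for adversarial or for random noise. We treat both. Logarithms are natural.

Let $R_L^*(\tau)$ be the largest asymptotic rate of binary codes with at most $L$ codewords in every ball of radius $\tau n$. Blinovsky [3] showed that it is positive exactly when $\tau$ is below
$$\tau_L^0=\frac12-2^{-L-1}\binom{L}{\lfloor L/2\rfloor}.$$
Write $\tau=\tau_L^0-\epsilon$. Random coding achieves a rate of order $\epsilon^2$. The volume bound matches this order when $\epsilon\gtrsim L^{-1/2}$. For smaller $\epsilon$ the following upper bounds are available.

- For every $L$, Blinovsky's bound [3] has order $\epsilon/\sqrt L$.
- For $L=1$ and $L=2$, linear programming gives order $\epsilon^2\log\frac1\epsilon$ [4], [5]. See [7] for recent progress on $L=1$.
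- For odd $L$ and small $\epsilon$, Polyanskiy's bound [6, Corollary 3] has order $L\epsilon^2\log\frac1\epsilon$.

Each of these exceeds $\epsilon^2$ by an unbounded factor. Our first result removes that factor, except in an exponentially thin layer next to $\tau_L^0$.

**Theorem 1.** *There is an absolute constant $C$ such that for all $L\ge1$ and $0<\epsilon\le\tau_L^0$,*
$$2\epsilon^2\le R_L^*(\tau_L^0-\epsilon)\le C\epsilon^2\Big(1+\frac1L\log\frac1\epsilon\Big).\tag{1}$$
*Moreover, if $L\to\infty$, $\epsilon\sqrt L\to0$ and $\log\frac1\epsilon=o(L)$, then*
$$\frac{2}{1-2/\pi}-o(1)\le\frac{R_L^*(\tau_L^0-\epsilon)}{\epsilon^2}\le\frac{2}{3/2-4/\pi}+o(1).\tag{2}$$

The constants in (2) are about $5.50$ and $8.82$, with ratio below $1.61$. The lower bounds only evaluate the random coding bound of [3]. Our contribution is the upper bounds.

**Corollary 2.** *Uniformly over all $L$ and all $\epsilon\ge2^{-L}$, we have $R_L^*(\tau_L^0-\epsilon)=\Theta(\epsilon^2)$. For every $L$, odd or even, $R_L^*$ has slope zero at $\tau_L^0$.*

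Next consider the binary symmetric channel with crossover probability $p\in(0,\frac12)$, and put $\gamma=\frac12\log\frac{1-p}p$. Let $P_e$ be the least average list-$L$ error probability of a code with $\lceil e^{nR}\rceil$ words, and let $E_L(R)=\limsup_n-\frac1n\log P_e$. Define
$$E_0(s)=\log\cosh\gamma-(1+s)\log\cosh\frac\gamma{1+s},\qquad E_{r,L}(R)=\max_{0\le s\le L}\,[E_0(s)-sR].$$
The sphere-packing exponent $E_{sp}$ is the corresponding supremum over all $s\ge0$. The following is known.

- We have $E_{r,L}\le E_L\le E_{sp}$ [1], [8], [9]. The bounds agree above the critical rate $R_{cr}=E_0'(L)\sim\gamma^2/(2L^2)$. Below it, $E_{r,L}(R)=E_0(L)-LR$.
- The exponent at zero rate is known [10], [11].
- For $L=1$, Barg and McGregor [12] and Burnashev [13] extended the equality $E_1=E_{r,1}$ to an interval below $R_{cr}$.

Our second result determines $E_L$ on all but an $O(1/L)$ fraction of $(0,R_{cr})$.

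**Theorem 3.** *Fix $p$. There is a constant $C=C(p)$ such that for all sufficiently large $L$,*
$$E_L(R)=E_{r,L}(R)\qquad\text{whenever}\qquad R\ge\frac{\gamma^4}{2L^3}\Big(1+\frac{C\log L}{L}\Big).\tag{3}$$
*On the other hand, $E_L(R)>E_{r,L}(R)$ for $0<R<(1-o(1))\,\gamma^4/(4L^3)$.*

The second statement follows from ordinary expurgation. Thus the rate at which random codes stop being optimal is located within a factor of $2+o(1)$.

Several questions remain open.

1. For $L=1$, the gap in (1) is the classical one between the Gilbert–Varshamov and linear-programming bounds. We do not narrow it.
2. We do not know the true constants in (2) and in Theorem 3.
3. Our results do not settle how fast $R_L^*(\tau)$ approaches capacity at fixed $\tau$, cf. [14].

We end with the idea of the proofs. Following Kalai and Linial [15], the papers [5], [6] find one codeword with many close neighbors. We repeat such a step among the neighbors, $L$ times in all. In a random code, a correlation $a$ costs about $a^2/2$ in rate. In an arbitrary code our estimate allows a cost of order $a^2\log\frac1a$, but an expensive step yields a larger correlation than requested. Adjusting the exponent of the test polynomial from step to step keeps the total cost at $La^2/2+O(a^2\log\frac1a)$.

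A single step uses Sidelnikov's moment inequality [16]. It also uses positivity of mixed moments to control several inner products at once, an idea that appears in work of Balister et al. [17] on Ramsey numbers. The minimax description of the radius is as in [6], [18].

## II. Proofs

Words lie in $\{\pm1\}^n$, and $k=L+1$. Let $U_1,\dots,U_k$ be independent uniform signs, $S=\sum U_i$ and $s_k=\mathbb E|S|$. Then $\tau_L^0=\frac12(1-s_k/k)$. Put
$$\Omega=\Big\{\omega\in[0,\infty)^k:\ \sum\omega_i=k\Big\}.$$

The limit $n\to\infty$ is always taken first, and we pass to subsequences freely. Codes may be multisets, in which case "distinct" refers to messages. After a suitable translation, at least a fraction $1/(n+1)$ of any code has weight $\lfloor n/2\rfloor$. We call this part the *balanced subcode*.

If signs $X,X'$ have common mean $\mu\in(-1,1)$ and correlation coefficient $r$, their law is $P(x)P(x')(1+r\hat x\hat x')$, where $\hat x=(x-\mu)/\sqrt{1-\mu^2}$. Denote their mutual information by $i(\mu,r)$. Differentiation gives $i(\mu,0)=\partial_ri(\mu,0)=0$ and
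$$\partial_r^2i(\mu,r)=1+O\Big(\frac{|r|}{1-\mu^2}\Big)\qquad\text{for }|r|\le\frac{1-\mu^2}8.\tag{4}$$
When $|\mu|=1$ we set $r=0$ and $i=0$.

### A. Proof of Theorem 1

A *family* is a sequence, indexed by $n$, of pairs $(\xi,B)$. Here $\xi\in\Sigma^n$ for a fixed finite set $\Sigma$, and all words of $B$ have the same joint type with $\xi$. We require this type to converge to the law of a pair $(\Xi,X)$, and $\frac1n\log|B|$ to converge. The latter limit is the *rate*, and $\mathbb E[X|\Xi]$ is the *mean*.

A *chain* starts from a family $(\xi,B_1)$. Step $j$, for $1\le j<k$, picks $x_j\in B_j$ and $B_{j+1}\subset B_j$ so that $((\xi,x_1,\dots,x_j),B_{j+1})$ is a family. At the end we pick any $x_k\in B_k$. Let $R_j$ be the rate of $B_j$. As long as $R_{j+1}>0$ we remove $x_j$ from $B_{j+1}$, so the chosen words are distinct if $R_k>0$.

Let $(\Xi,X_1,\dots,X_k)$ have the limiting joint type, and let $\mathcal F_j$ be generated by $\Xi,X_1,\dots,X_j$. Put $\mu_j=\mathbb E[X_{j+1}|\mathcal F_j]$. Since $B_{j+1}\subset B_j$, the signs $X_j$ and $X_{j+1}$ have the same law given $\mathcal F_{j-1}$. (Such sequences are studied in [19].) Let $r_j$ be their correlation coefficient given $\mathcal F_{j-1}$. Then $(\mu_j)$ is a martingale, and
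$$\mu_j-\mu_{j-1}=r_j(X_j-\mu_{j-1}).\tag{5}$$

Define $\chi(t)=t-1-(t-1)^2/50$ for $0\le t\le20$, and $\chi(t)=2\log t$ for $t>20$. Note that
$$\chi(t)\le t-1,\qquad\chi(t)\le12+2\log^+t.\tag{6}$$
The following lemma, proved in Section II-B, underlies both theorems.

**Lemma 4.** *Fix $A>0$. Before step $j$, knowing the law of $(\Xi,X_1,\dots,X_j)$, prescribe $\mathcal F_{j-1}$-measurable targets $\bar r_j\in[0,1]$ and weights $w_j\ge0$. At each point let them be both zero, or both positive with*
$$|\mu_{j-1}|<1,\qquad w_j\big(250+2\log(1/\bar r_j)\big)\le A.$$
*Put $I_j=\mathbb E\,i(\mu_{j-1},\bar r_j)$ and $\Gamma_j=\mathbb E[w_j\chi(r_j/\bar r_j)]$, where terms of weight zero are omitted. Then the steps can be made so that $r_j\ge0$ and, for some positive numbers $\theta_1=1,\theta_2,\dots,\theta_k$,*
$$0\le R_j-R_{j+1}\le I_j+A(\theta_j-\theta_{j+1}),\qquad A\log\frac{\theta_j}{\theta_{j+1}}\le\Gamma_j.\tag{7}$$
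*The word $x_j$ may be required to lie in any prescribed half of $B_j$.*

Summing the first part of (7) gives
$$R_{j+1}>R_1-A-\sum_{i\le j}I_i.\tag{8}$$

The next lemma evaluates expectations along a chain. We extend functions on $\{\pm1\}^k$ multilinearly to $[-1,1]^k$.

**Lemma 5.** *Let $z_j=(X_1,\dots,X_j,\mu_0,\dots,\mu_0)$ and $\varrho_j=(\mu_{j-1}-\mu_0)^2+r_j(1-\mu_{j-1}^2)$. For every $f$,*
$$\mathbb Ef(X)=\mathbb Ef(z_0)+\sum_{j<m}\mathbb E\big[\varrho_j\,\partial_j\partial_mf(z_{j-1})\big].$$

*Proof.* Let $M_j=f(z_j)+(\mu_j-\mu_0)\sum_{m>j}\partial_mf(z_j)$ for $j<k$, and $M_k=f(X)$. Every multilinear $h$ satisfies
$$h(z_j)=h(z_{j-1})+(X_j-\mu_0)\,\partial_jh(z_{j-1}).$$
Apply this to $f$ and to each $\partial_mf$. Since $\mathbb E[(X_j-\mu_0)(\mu_j-\mu_0)|\mathcal F_{j-1}]=\varrho_j$, we obtain
$$\mathbb E[M_j|\mathcal F_{j-1}]=M_{j-1}+\varrho_j\sum_{m>j}\partial_j\partial_mf(z_{j-1}),$$
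where the last term is absent for $j=k$. Sum over $j$. ∎

Suppose that $f(x)=\phi(\omega\cdot x)$ on the cube, with $\phi$ convex and $\omega\in\Omega$. Then all $\partial_j\partial_mf$ are nonnegative. Also, $f(\mu,\dots,\mu)$ is convex and symmetric in $\omega$, so it is smallest at $\omega=\mathbf 1$. Denote this smallest value by $\phi_k(\mu)$. It is the expectation of $\phi$ at a sum of $k$ independent signs of mean $\mu$. If $S'$ is a sum of $k-2$ such signs, then
$$\phi_k''(\mu)=\frac{k(k-1)}4\,\mathbb E\big[\phi(S'+2)-2\phi(S')+\phi(S'-2)\big].\tag{9}$$
Lemma 4 with zero targets and small $A$, followed by Lemma 5, now gives a form of Blinovsky's zero-rate bound.

**Lemma 6.** *A family of positive rate and mean $\mu$ contains $k$ distinct words whose limiting type satisfies $\mathbb E\phi(\omega\cdot X)\ge\mathbb E\phi_k(\mu)$ for all convex $\phi$ and all $\omega\in\Omega$.*

We turn to the theorem. Put $\eta=\epsilon\sqrt k$.

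**Lower bounds.** If $k$ words lie in a ball of radius $\tau n$, their absolute column sums average at least $s_k+2\eta\sqrt k$. For random words this has probability at most $e^{-nJ}$, where
$$J=\sup_{\lambda\ge0}\big[2\eta\lambda-\log\mathbb Ee^{\lambda\zeta}\big],\qquad\zeta=\frac{|S|-s_k}{\sqrt k}.$$
Deleting one word from each such set gives $R_L^*(\tau)\ge J/L$. The bounded differences inequality gives $\log\mathbb Ee^{\lambda\zeta}\le\lambda^2/2$, hence $J\ge2k\epsilon^2$. If $k\to\infty$ and $\lambda\to0$, then $\log\mathbb Ee^{\lambda\zeta}\sim(1-2/\pi)\lambda^2/2$. This gives the lower bound in (2).

**Upper bounds.** The volume bound gives $R_L^*(\tau)\le(1-2\tau)^2\le(2+1/\eta)^2\epsilon^2$. So if (1) fails for every $C$, it fails along a sequence of pairs $(k,\epsilon)$ with $\eta\to0$, of one of three kinds:

- (a) $k\to\infty$ and $\log\frac1\epsilon=o(k)$;
- (b) $k\to\infty$ and $\eta\le1/k$;
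- (c) $k$ is constant.

We prove (2) in case (a), and (1) in the other two cases. Below, $o(1)$ refers to this sequence. Take codes of radius $\tau$ and rate $R=R_L^*(\tau)$. We apply Lemma 4 to the balanced subcode with $\xi$ constant, so that $\mu_0=0$ and $R_1=R$.

*Step 1: the radius constraint.* By the minimax theorem,
$$\max_{m:\{\pm1\}^k\to[-1,1]}\ \min_i\mathbb E[X_i\,m(X)]=\frac1k\min_{\omega\in\Omega}\mathbb E|\omega\cdot X|.$$
Up to rounding, any $m$ is realized by a center having mean $m(x)$ on the columns equal to $x$. So the limiting type of any $k$ distinct codewords satisfies
$$\min_{\omega\in\Omega}\mathbb E|\omega\cdot X|\le s_k+2\eta\sqrt k.\tag{10}$$
For a chain with $R_k>0$, fix a minimizing $\omega$. Since $\varrho_j\ge r_j$, Lemma 5 gives
$$\big(\mathbb E|\omega\cdot U|-s_k\big)+\sum_{j<k}\mathbb E[r_jb_j]\le2\eta\sqrt k,\tag{11}$$
where every term on the left is nonnegative. Here, with $h_j=\sum_{i<j}\omega_iX_i$ and $T_j=h_j+\sum_{m>j}\omega_mU_m$,
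$$b_j=\mathbb E_U\Big[\operatorname{sgn}(T_j)\min(|T_j|,\omega_j)\sum_{m>j}U_m\Big].\tag{12}$$

*Step 2: the means stay small.* Let $g=\phi_k-s_k$ for $\phi(u)=|u|$. This function is even and convex, and $g(0)=0$. By (9), $g''\ge ck^{3/2}$ on $[-k^{-1/2},k^{-1/2}]$. Put $\psi(u)=\min(u^2,|u|)$. For $|\mu|\le1/(2\sqrt k)$ it follows that
$$g(\mu+\Delta)-g(\mu)-g'(\mu)\Delta\ge c\sqrt k\,\psi(\sqrt k\Delta).\tag{13}$$
We also use the inequality $|u|\le s+\psi(u)/s$, valid for $0<s\le1$.

If $R_{j+1}>0$, Lemma 6 and (10) give $\mathbb Eg(\mu_j)\le2\eta\sqrt k$. Taking $\mu=0$ in (13) and $s=\sqrt\eta$, we get
$$\mathbb E|\mu_j|\le C\sqrt{\eta/k}.\tag{14}$$
If $R_k>0$, sum (13) along the martingale (5) over the events $\{|\mu_{j-1}|\le1/(2\sqrt k)\}$, using convexity outside them. The corresponding expectations of $\psi(\sqrt k\,r_j)$ then total at most $C\eta$. With $s=k^{-1/2}$ this gives
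$$\sum_j\mathbb E\big[r_j;\ |\mu_{j-1}|\le1/(2\sqrt k)\big]\le C.\tag{15}$$

*Step 3: $\omega$ is nearly uniform in cases (a) and (b).* Let $d=\omega-\mathbf 1$, and let $\|\cdot\|$ be the Euclidean norm. We claim that
$$\|d\|^2\le C(1+k\eta).\tag{16}$$
Jensen's inequality gives $\mathbb E[\,|\omega\cdot U|\mid S]\ge|S|$. Given $S$ with $|S|\le k/2$, choose at random $\lfloor k/4\rfloor$ disjoint pairs $\{i,i'\}$ with $U_i=-U_{i'}$. They form a uniformly random partial matching. Given the matching and the remaining signs, the orientations of the pairs are independent and uniform.

The sum $Q=\sum(d_i-d_{i'})^2$ over the pairs satisfies $Q\le2\|d\|^2$ and $\mathbb EQ\ge c\|d\|^2$. Khintchine's inequality therefore gives
$$\mathbb E[\,|\omega\cdot U|\mid S]\ge c\,\mathbb E\sqrt Q\ge c'\|d\|.$$
Once $\|d\|$ exceeds a suitable constant, (11) yields
$$2\eta\sqrt k\ge\mathbb E\big[(c'\|d\|-|S|)^+;\ |S|\le k/2\big]\ge c\|d\|\min\big(1,\|d\|/\sqrt k\big),$$
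and (16) follows.

Let $\varphi$ be the standard normal density, let $G_u\sim N(0,u)$, and define
$$\beta(u,z)=\mathbb E[G_{1-u}\operatorname{sgn}(z+G_{1-u})]=2\sqrt{1-u}\;\varphi\Big(\frac z{\sqrt{1-u}}\Big)\le1.$$
Fix $0<\delta\le\frac14$. Constants may now depend on $\delta$. By (16), $\sum_{m>j}d_mU_m$ has variance $o(k)$. So (12) and the central limit theorem give
$$b_j=\omega_j\sqrt k\,\big(\beta(j/k,h_j/\sqrt k)+o(1)\big),\tag{17}$$
uniformly in $h_j$, in $j\le(1-\delta)k$ and in $\omega_j\in[\frac12,2]$.

*Step 4: the targets in cases (a) and (b).* Let $a=K\eta/k$ for a constant $K$, so that $ka^2=K^2\epsilon^2$. Put $Z_j=k^{-1/2}\sum_{i<j}X_i$. Let $\mathcal A_j$ be the event that
$$j\le(1-\delta)k,\qquad|Z_j|\le1/\delta,\qquad|\mu_{j-1}|\le1/(2\sqrt k).$$
Choose
$$\bar r_j=a\,\beta(j/k,Z_j)\,1_{\mathcal A_j},\qquad w_j=\bar r_j^2,$$
and write $W_j=\mathbb Ew_j$. By (4), $I_j=(\frac12+o(1))W_j$.

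Suppose $R_j>0$. Couple the $X_i$ with independent uniform signs so that the $i$th pair disagrees with probability $\mathbb E|\mu_{i-1}|/2$. By (14), $Z_j$ is within $C\sqrt\eta$ in mean of a normalized simple random walk, and the condition on $\mu_{j-1}$ fails with probability $o(1)$. Hence, uniformly in $j\le(1-\delta)k$,
$$W_j/a^2=\mathbb E\big[\beta(j/k,G_{j/k})^2;\ |G_{j/k}|\le1/\delta\big]+o(1).$$
Define $v_\delta=\int_0^{1-\delta}\mathbb E[\beta(u,G_u)^2;|G_u|\le1/\delta]\,du$. As $\delta\to0$, it increases to
$$v=\frac2\pi\int_0^1\frac{(1-u)^2}{\sqrt{1-u^2}}\,du=\frac32-\frac4\pi.$$
Induction with (8) now shows that $R_k>0$ and $\sum W_j=(v_\delta+o(1))ka^2$, provided that
$$R\ge A+(v_\delta/2+o(1))\,ka^2.\tag{18}$$

*Step 5: case (a).* Suppose that $R\ge\kappa\epsilon^2$ with $\kappa>2/v$. Choose $K>2/v$ with $K^2v/2<\kappa$, and then $\delta$ with $(1-2\delta)Kv_\delta>2$. Take $A=a^2(250+2\log\frac1a)$. This is $o(ka^2)$, so (18) holds. By (7), $\theta_k\le1+\sum I_j/A$, and so
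$$\sum\Gamma_j\ge-A\log\theta_k\ge-\Big(A\sum I_j\Big)^{1/2}=-o(ka^2).$$

Let $\mathcal G_j$ be the event that $|d_j|\le\delta$ and $|\sum_{i<j}d_iX_i|\le\delta'\sqrt k$. If $\delta'=\delta'(\delta)$ is small enough, (17) shows that on $\mathcal G_j$,
$$b_j\ge(1-2\delta)\sqrt k\;\bar r_j/a.\tag{19}$$
At most $\|d\|^2/\delta^2$ indices have $|d_j|>\delta$. The martingale $\sum_{i<j}d_i(X_i-\mu_{i-1})$ has variance at most $\|d\|^2$. By (14), $\mathbb E|\sum_{i<j}d_i\mu_{i-1}|\le C\sqrt{k\eta}$. Together with (16), these facts give
$$\frac1k\sum_j\mathbb P(\mathcal G_j^c)\le C\Big(\frac1k+\sqrt\eta\Big).\tag{20}$$

Write $t_j=r_j/\bar r_j$. Use the first bound in (6) on $\mathcal G_j$ and the second on its complement:
$$\sum_j\mathbb E[r_j\bar r_j;\mathcal G_j]\ge\sum_j(W_j+\Gamma_j)-\sum_j\mathbb E\big[w_j(13+2\log^+t_j);\mathcal G_j^c\big].$$
We have $\log^+t\le2\log\frac1\eta+\eta^2t$, and $\sum\mathbb E[w_jt_j]\le Ca$ by (15). By (20), the subtracted sum is at most
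$$Cka^2\Big(\frac1k+\sqrt\eta\Big)\log\frac1\eta+C\eta^2a=o(ka^2).$$
So $\sum\mathbb E[r_j\bar r_j;\mathcal G_j]\ge(v_\delta-o(1))ka^2$. Now (11) and (19) give $2\ge(1-2\delta)Kv_\delta-o(1)$, a contradiction. This proves (2).

*Step 6: case (b).* By (7), $\Gamma_j\ge A(1-\theta_{j+1}/\theta_j)\ge-I_j/\theta_j$. With (6), this gives
$$\mathbb E[r_j\bar r_j]\ge W_j+\Gamma_j,\qquad\text{and}\qquad W_j+\Gamma_j\ge0.4\,W_j\ \text{ if }\theta_j\ge0.9.\tag{21}$$

Take $\delta=\frac14$ and $A=C_1a^2(k+\log\frac1a)$ with $C_1$ large, and suppose that (18) holds. By (16), $\|d\|\le C$. So $\omega_j\in[\frac12,2]$ for all but boundedly many indices, and $|h_j|\le C\sqrt k$ on $\mathcal A_j$. For the non-exceptional indices, (17) gives $b_j\ge c\sqrt k\,\bar r_j/a$. For every index, (6) gives $\Gamma_j\le3a^2\log\frac1a$. These constants do not depend on $K$ or $C_1$.

We claim that the non-exceptional indices contribute at least $cka^2$ to $\sum\mathbb E[r_j\bar r_j]$. If every $\theta_j\ge0.9$, this follows from the second part of (21). Otherwise (7) gives $\sum_{i<j}\Gamma_i\ge A/10$ for some $j$, and the claim follows from the first part of (21) when $C_1$ is large.

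Now (11) gives $2\ge cK$, which is false for large $K$. Hence (18) fails, and $R=O(\epsilon^2(1+k^{-1}\log\frac1\epsilon))$.

*Step 7: case (c).* Let $a=K\epsilon$ and $A=30a^2\log\frac1a$, and suppose that $R\ge2A$. Take $\bar r_j=a$ and $w_j=a^2$ for $j\le\min(2,k-1)$, and zero targets afterwards. By (14), $|\mu_1|=r_1=o(1)$. So these targets are allowed, $I_j=(\frac12+o(1))a^2$ for these $j$, and $R_k>0$ by (8). Also $\Gamma_1\le A/10$, so $\theta_2\ge0.9$. Thus (21) gives $\mathbb Er_j\ge0.4a$ for these $j$.

Consider the continuous function
$$\omega\mapsto\big(\mathbb E|\omega\cdot U|-s_k\big)+b_1+\min_{X_1}b_2$$
on $\Omega$. Its first term is positive if $\omega$ has just one nonzero entry. The same holds if $\omega_1=\omega_2=0$, because $s_{k-2}/(k-2)>s_k/k$. Otherwise let $j\le2$ be the first index with $\omega_j>0$. Then $h_j=0$, and (12) is the correlation of $\sum_{m>j}U_m$ with a nonconstant monotone function, so $b_j>0$.

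The function is therefore at least some $c_k>0$ throughout $\Omega$. By (11), $0.4c_kK\epsilon\le2k\epsilon$, which is false for large $K$. Hence $R<2A=O(\epsilon^2\log\frac1\epsilon)$. This completes the proof of Theorem 1. ∎

### B. Proof of Lemma 4

We first treat a single step.

**Lemma 7.** *Let $(\xi,B)$ be a family with mean $\mu$. Let $\bar r\in[0,1]$ and $w\ge0$ be functions of $\Xi$ that at each point are both zero, or both positive with $|\mu|<1$. Then one step of a chain can be made with correlation $r\ge0$ and a loss of rate at most*
$$\mathbb E\big[i(\mu,\bar r)+w\log(r/\bar r)\big].$$
*In particular, $r>0$ almost surely on $\{w>0\}$.*

*Proof.* Let $\mathcal T\supset B$ be the conditional type class given $\xi$. For $\sigma\in\Sigma$, let $\mu^{(n)}_\sigma$ be the mean of its words over the positions $l$ with $\xi_l=\sigma$. Define
$$V_\sigma(x,x')=\frac1n\sum_{l:\,\xi_l=\sigma}(x_l-\mu_\sigma^{(n)})(x_l'-\mu_\sigma^{(n)})\in[-1,1].$$
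These kernels are positive semidefinite, and so are all monomials in them. Write $\mathbb E_B$ for the average over two independent uniform words of $B$. Then $\mathbb E_B$ of every monomial is nonnegative.

Let $p_\sigma=\mathbb P(\Xi=\sigma)$ and $m_\sigma=2\lceil np_\sigma w(\sigma)/2\rceil$, and put $F=\prod_\sigma V_\sigma^{m_\sigma}\ge0$. The coordinate permutations fixing $\xi$ act transitively on $\mathcal T$, so $F$ has constant row sums there. Evaluating its quadratic form on the difference of the uniform measures on $B$ and $\mathcal T$ gives $\mathbb E_BF\ge\mathbb E_{\mathcal T}F$. Retaining only pairs of one type, with correlations tending to $\bar r$, we get
$$\mathbb E_BF\ge\exp\Big\{n\,\mathbb E\big[w\log((1-\mu^2)\bar r)-i(\mu,\bar r)\big]-o(n)\Big\}.\tag{22}$$

To control the signs, let $q=\lceil\sqrt n\rceil$ and put
$$H=\prod_\sigma(1+V_\sigma)^q,\qquad\bar H=\prod_\sigma(1+|V_\sigma|)^q.$$
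For every choice of signs, expansion into monomials gives $\mathbb E_B[F\prod(1\pm V_\sigma)^q]\le\mathbb E_B[FH]$. Therefore $\mathbb E_B[F\bar H]\le2^{|\Sigma|}\mathbb E_B[FH]$.

Take the joint type of $(\xi,x,x')$ that contributes most to $\mathbb E_B[FH]$. Let $\nu$ be the fraction of pairs having this type. At this type,
$$\nu FH\ge n^{-O(1)}\,\mathbb E_B[F\bar H].$$
The expectation on the right is at least $\nu F\bar H$. So $H/\bar H\ge n^{-O(1)}$, which forces $V_\sigma\ge-O(n^{-1/2}\log n)$ for every $\sigma$. In the limit, $r\ge0$.

The same expectation is also at least $\mathbb E_BF$. Since $H\le e^{O(\sqrt n)}$, we get $\nu F\ge e^{-o(n)}\mathbb E_BF$. Comparison with (22) gives
$$-\frac1n\log\nu\le\mathbb E\big[i(\mu,\bar r)+w\log(r/\bar r)\big]+o(1).$$
Some $x\in B$ has at least $\nu|B|$ partners of this type. They form the next family. ∎

*Proof of Lemma 4.* At step $j$, apply Lemma 7 to the prescribed half of $B_j$, with target $\bar r_j$ and weight $\theta_jw_j$. Set
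$$\Lambda_j=\mathbb E[w_j\log(r_j/\bar r_j)]\le A/2,\qquad\theta_{j+1}=\theta_j(1-\Lambda_j/A)>0.$$
The loss of rate is at most $I_j+\theta_j\Lambda_j$, which is the first part of (7).

For the second part, Jensen's inequality reduces the claim to the pointwise bound
$$-N\log\Big(1-\frac{\log t}N\Big)\le\chi(t),$$
where $N=A/w_j\ge250$, $t=r_j/\bar r_j$ and $\log t\le N/2$. For $t>20$, use $-\log(1-u)\le2u$ on $[0,\frac12]$. For $t\le20$, we have $|\chi(t)|\le1.02|t-1|$, and hence
$$N\big(1-e^{-\chi(t)/N}\big)\ge\chi(t)-\frac{\chi(t)^2}N\ge t-1-\frac{(t-1)^2}{40}\ge\log t.$$
This is equivalent to the required bound. ∎

### C. Proof of Theorem 3

We carry a sign $Y$, representing the channel output, along the chain. Define the *strength* of a pair of signs as $\frac14\big|\log\frac{P_{++}P_{--}}{P_{+-}P_{-+}}\big|$, or as zero if one sign is constant.

**Lemma 8.** *Let $(X,Y)$ have strength $\sigma>0$, smaller than a suitable absolute constant. Put $\mu=\mathbb EX$, $\bar r=\operatorname{corr}(X,Y)^2$ and $w=\bar r\,\partial_ri(\mu,\bar r)$. Then*
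$$\bar r\le(1+O(\sigma))\sigma^2,\qquad w=(1+O(\sigma^2))\bar r^2,\qquad i(\mu,\bar r)=(\tfrac12+O(\sigma^2))\bar r^2.$$
*For each $r\in[0,1]$ there is a sign $X'$ such that $(X',Y)$ has the law of $(X,Y)$, $\operatorname{corr}(X,X')=r$, and*
$$I(X;Y)-I(X';Y|X)\ge i(\mu,\bar r)+w\chi(r/\bar r).\tag{23}$$
*Given either value of $X$, the pair $(X',Y)$ has strength at most $\sigma(1+O(\sigma^2))$.*

*Proof.* We have $P(x,y)=(1+O(\sigma))P(x)P(y)$ and $\operatorname{Cov}(X,Y)=4(P_{++}P_{--}-P_{+-}P_{-+})$. It follows that
$$\bar r=(1+O(\sigma))\,\sigma^2\operatorname{Var}X\operatorname{Var}Y,\qquad I(X;Y)=(\tfrac12+O(\sigma))\,\bar r.\tag{24}$$
With (4), this proves the first three estimates.

Given $Y=y$, let $X,X'$ both have law $P(\cdot|y)$, with correlation $\lambda=(r-\bar r)/(1-\bar r)$. This is always possible for $\lambda\ge0$. For $\lambda<0$ it is possible because $|\lambda|=O(\sigma^2)\operatorname{Var}(X|y)$ by (24). The unconditional correlation is then $r$.

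Given $X=x$ and $Y=y$, the odds of $X'=x$ are $(o_y+\lambda)/(1-\lambda)$, where $o_y=P(x|y)/P(-x|y)\ge\frac14\operatorname{Var}(X|y)$. Between the two values $o_y$, the derivative of $\log(o+\lambda)$ with respect to $\log o$ lies in $[0,1+O(\sigma^2)]$. This proves the claim about strength. If $\lambda=1$, the conditional strength is zero.

Let $\Psi(r)$ be the left side of (23). The chain rule gives
$$\Psi(r)=i(\mu,r)-\mathbb E\,i(\mathbb E[X|Y],\lambda)=2I(X;Y)-I(X,X';Y).$$
The first expression shows that $\Psi(\bar r)=i(\mu,\bar r)$ and $\bar r\Psi'(\bar r)=w$. By (4), it also gives $\Psi''=O(\sigma^2)$ on $[0,20\bar r]$. This proves (23) on that interval.

The second expression shows that $\Psi$ is concave, and $\Psi(1)=I(X;Y)$. For $t=r/\bar r>20$, (24) therefore gives
$$\Psi(r)-\Psi(\bar r)\ge\lambda\big(\Psi(1)-\Psi(\bar r)\big)\ge0.4\,w(t-1)\ge2w\log t.$$
This proves (23) in the remaining range. ∎

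Constants may now depend on $p$. Put $\alpha=\gamma/k$ and $\rho=\tanh\alpha$. The channel is $W(y|x)=e^{\gamma xy}/(2\cosh\gamma)$, and
$$R_{cr}=\alpha\rho-\log\cosh\alpha\le\alpha^2/2,\qquad\gamma\rho-\log\cosh\gamma=kR_{cr}-E_0(L).$$

The straight-line bound, a consequence of [8, Theorems 1 and 2], states that for $0<R'<R''$ and $0\le\lambda\le1$,
$$E_L(\lambda R'+(1-\lambda)R'')\le\lambda E_L(R')+(1-\lambda)E_{sp}(R'').$$
Take $R''=R_{cr}$. To prove (3), it then suffices to show that $E_L(R)\le E_0(L)-LR$ at the smallest rate $R$ allowed in (3). Let $\mathcal C$ be a sequence of codes attaining $E_L(R)$.

*Step 1: reduction to counting.* Fix $0<\delta<\rho/6$. Say that $x$ *covers* $y$ if $x\cdot y\ge n(\rho-\delta)$. Let $N(y)$ be the number of words of the balanced subcode covering $y$. If $N(y)\ge k$, one of them is missing from the decoder's list. So, with $y$ uniform,
$$P_e\ge\exp\{n(kR_{cr}-E_0(L)-R-\gamma\delta-o(1))\}\;\mathbb P(N(y)\ge k).\tag{25}$$

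For distinct words of the balanced subcode, let $\mathcal Z(x_1,\dots,x_k)$ be the probability that they all cover $y$ and $N(y)\le e^{\delta n}$. For a shorter tuple, define $\mathcal Z$ by summing over its completions. Then
$$\mathcal Z(\emptyset)\le e^{k\delta n}\,\mathbb P(N(y)\ge k).\tag{26}$$

*Step 2: the chain.* Apply Lemma 4 to the balanced subcode. Take each $x_j$, including $x_k$, from the half of $B_j$ on which $\mathcal Z(x_1,\dots,x_{j-1},\cdot)$ is smallest. This ensures that
$$\mathcal Z(\emptyset)\ge\mathcal Z(x_1,\dots,x_k)\prod_j\lfloor|B_j|/2\rfloor.\tag{27}$$

To choose the targets, start with a uniform sign $Y$ such that $\mathbb E[X_1Y]=\rho$. This pair has strength $\alpha$ and mutual information $R_{cr}$. At step $j$, take $\bar r_j$ and $w_j$ from Lemma 8, applied to $(X_j,Y)$ given $\mathcal F_{j-1}$. Once $r_j$ is known, use that lemma to extend the joint law to $(X_1,\dots,X_{j+1},Y)$. Where the strength is zero, take $\bar r_j=w_j=0$ and keep $Y$ conditionally independent of $(X_j,X_{j+1})$. In this way $\mathbb E[X_jY]=\rho$ for every $j$.

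All strengths are at most $\alpha(1+C\alpha^2)^k=\alpha(1+O(1/k))$. Hence $I_j\le\frac12\alpha^4(1+O(1/k))$, and we may take $A=C\alpha^4\log k$. By (8), all $R_j$ are positive if the constant in (3) is large enough.

Let $D_j=I(X_j;Y|X_1,\dots,X_{j-1})$. Using (7), then $1-\theta\le\log\frac1\theta$, and then (23), we get
$$0\le R-R_j\le\sum_{i<j}I_i+A(1-\theta_j)\le\sum_{i<j}(I_i+\Gamma_i)\le R_{cr}-D_j.$$
Thus $D=I(X_1,\dots,X_k;Y)=\sum D_j$ satisfies
$$\sum_jR_j-D\ge k(R-R_{cr}),\qquad D\le kR_{cr}.\tag{28}$$

*Step 3: bounding $\mathcal Z(x_1,\dots,x_k)$.* Let $m=\mathbb E[Y|X_1,\dots,X_k]$, set to zero on columns of probability zero. Pinsker's inequality and (28) give $\mathbb Em^2\le k\alpha^2$.

Let $P_m$ be the product law of $y$ whose mean $m_l$ at position $l$ is $m(x_{1,l},\dots,x_{k,l})$. With $P_m$-probability tending to one, all $x_j$ cover $y$ and $2^nP_m(y)=e^{nD+o(n)}$.

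Call a codeword $x$ *aligned* if $\sum_lx_lm_l\ge n\rho/2$. By Hoeffding's inequality, any other codeword covers $y$ with $P_m$-probability at most $e^{-n\rho^2/18}$. For large $k$ we have $R<\rho^2/18$, so with high probability only aligned words cover $y$.

Suppose there are at most $e^{\delta n}$ aligned words. Then $\mathcal Z(x_1,\dots,x_k)\ge e^{-nD-o(n)}$. Combining (25)–(28), we obtain
$$E_L(R)\le E_0(L)-LR+(\gamma+k)\delta.\tag{29}$$

*Step 4: many aligned words.* Otherwise the aligned words contain a family of positive rate, with $\xi=(x_1,\dots,x_k)$. Its mean satisfies $\mathbb E[\mu m]\ge\rho/2$. By Cauchy–Schwarz, $\mathbb E\mu^2\ge1/(5k)$ for large $k$.

Apply Lemma 6 with $\phi(u)=\log\cosh(\alpha u)$. The function $\phi_k$ is even, and (9) gives $\phi_k''\ge k(k-1)\alpha^2/\cosh^2\gamma\ge c$. From $\log\cosh u\ge u^2/2-u^4/12$ we get $\phi_k(0)\ge k\log\cosh\alpha-C/k^2$. So there are distinct codewords $x_1',\dots,x_k'$ whose limiting type satisfies
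$$\min_{\omega\in\Omega}\mathbb E\log\cosh(\alpha\,\omega\cdot X')\ge k\log\cosh\alpha+c'/k.$$

Let $e(u)$ be the divergence of a sign of mean $u$ from a uniform sign. Since $\log\cosh z=\max_u[zu-e(u)]$, the minimax theorem identifies the left side above with
$$\max_{m'}\Big[\gamma\min_i\mathbb E[X_i'\,m'(X')]-\mathbb E\,e(m'(X'))\Big].$$
Summing over the outputs whose conditional type realizes the maximizer gives
$$|\mathcal C|\,P_e\ge\sum_y\min_iW^n(y|x_i')\ge\exp\{-n(E_0(L)-c'/k+o(1))\}.$$
Since $kR=O(k^{-2})$, this again implies (29) for large $k$, independently of $\delta$. Letting $\delta\to0$ proves (3).

*Step 5: lower rates.* Let $J=\sum_y\prod_iW(y|U_i)^{1/k}=\cosh(\alpha S)/\cosh\gamma$, so that $\mathbb EJ=e^{-E_0(L)}$. A list error requires $L$ other words at least as likely as the transmitted one. In a random code of size $M$, the error probability of a given message therefore has $s$th moment at most $M^L(\mathbb EJ^s)^n$, for $0<s\le1$. Discarding the worse half of the messages gives the expurgated bound (cf. [9], [10])
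$$E_L(R)\ge-\frac1s\big(LR+\log\mathbb EJ^s\big).$$

At $s=1$ the right side equals $E_0(L)-LR$. Its derivative there is $LR-\mathbb E[\hat J\log\hat J]$, where $\hat J=J/\mathbb EJ$. The variable $k(\hat J-1)$ converges in distribution, and with all moments, to $\frac{\gamma^2}2(G^2-1)$ for a standard normal $G$. Hence $\mathbb E[\hat J\log\hat J]\sim\gamma^4/(4k^2)$. For $R<(1-o(1))\gamma^4/(4L^3)$ the derivative is negative, so some $s<1$ gives $E_L(R)>E_{r,L}(R)$. ∎
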